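\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\tO}{\widetilde O}
\newcommand{\D}{\mathsf D}
\newcommand{\M}{\mathsf M}

\title{Sharp Thresholds for Polluted Duarte Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each site of $\Z^2$ starts out occupied with probability $p$, permanently closed with probability $q$, and empty otherwise. Under the Duarte rule, an empty site becomes occupied once two of its north, south and west neighbors are occupied. We prove that, as $p\to0$, the final density drops from $1$ to $0$ at $q=\frac{12}{7}p^3$. For the modified Duarte rule it drops at $q=2p^3/(\log^2(1/p)+\pi^2/3)$. We also find the sharp threshold for a two-parameter family of rules that share the universality class of the Duarte rule when $q=0$. Their critical exponents range over all rationals greater than $1$, so the classification of critical rules does not survive pollution. All thresholds are located up to a relative error that is a power of $p$.
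\end{abstract}

\section{Introduction}

Polluted bootstrap percolation describes growth among permanent obstacles. Independently, every site of $\Z^2$ is declared \emph{occupied} with probability $p$, \emph{closed} with probability $q$, and \emph{empty} otherwise. Only empty sites can change, and they do so in discrete time by one of the following rules.
\begin{itemize}
\item The \emph{Duarte rule} $\D$: a site becomes occupied when at least two of its north, south and west neighbors are occupied.
\item The rule $\M(j,\kappa)$, where $j,\kappa\ge1$ and $r=j+\kappa-1$: a site becomes occupied when its north or south neighbor is occupied, and so are at least $j$ of the $r$ nearest sites to its west.
\end{itemize}
The rule $\M(1,1)$ is the \emph{modified Duarte rule}.

When $q=0$, the rule $\D$, introduced in \cite{Dua}, is the basic example of a critical rule with drift. It fills $\Z^2$ for every $p>0$ \cite{Sch}. Its critical probability on the torus of side $n$ was found up to constants in \cite{Mou} and asymptotically in \cite{BDMS2}. More generally, \cite{BSU,BDMS1} classify critical rules by their stable directions and the difficulties of these directions. All the rules above have the same stable directions, namely the closed western semicircle and the direction east, which has difficulty $1$. They therefore belong to one universality class, with critical probability of order $(\log\log n)^2/\log n$.

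For $q>0$, the central problem is to determine how many closed sites it takes to stop the growth. Gravner and McDonald \cite{GM} showed that for the two-neighbor rule the transition occurs when $q$ is of order $p^2$. For the modified two-neighbor rule, Gravner, Holroyd, Lee and Sivakoff \cite{GHLS} placed it at $p^2/\log(1/p)$, up to a power of $\log\log(1/p)$. Higher dimensions are treated in \cite{GH,GHS,DYZ}, and pollution for a class of planar critical rules is discussed in \cite{GG}. (A further work on general planar rules, cited as [Gho] in \cite{GHLS}, was not available to us.) We know of no published result that gives the critical scaling for the Duarte rule, or the critical constant for any polluted critical rule on $\Z^2$.

Here we obtain both. Put $L=\log(1/p)$ and
\begin{equation}\label{eq:qstar}
q_*=q_*(p)=
\begin{cases}
\dfrac{12}{7}\,p^3 & \text{for }\D,\\[2ex]
\dfrac{2p^3}{L^2+\pi^2/3} & \text{for }\M(1,1),\\[2ex]
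\left(\dfrac{(\kappa-1)^2}{\kappa}\right)^{1/\kappa}p^{\,1+(j+1)/\kappa} & \text{for }\M(j,\kappa),\ j\ge1,\ \kappa\ge2.
\end{cases}
\end{equation}
From now on the rule is one of those listed in \eqref{eq:qstar}.

\begin{theorem}\label{thm:block}
There is $\gamma>0$ such that, if $p$ is small and $q\ge(1+p^\gamma)q_*$, then
$$\P(\text{the origin is eventually occupied})=p+O(p^2L^4),$$
and almost surely every cluster of eventually occupied sites is finite.
\end{theorem}

\begin{theorem}\label{thm:grow}
There is $\gamma>0$ such that, if $q\le(1-p^\gamma)q_*$, then
$$\P(\text{the origin is eventually occupied})\to1\qquad\text{as }p\to0,$$
and for small $p$ there is almost surely an infinite cluster of eventually occupied sites.
\end{theorem}

Every rational number greater than $1$ equals $1+(j+1)/\kappa$ for some $j\ge1$ and $\kappa\ge2$. Hence every such number is the pollution exponent of a rule in the Duarte universality class. We do not optimize $\gamma$, and the exponent of a general critical rule remains undetermined.

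The constants come from a balance of two effects. Read from west to east, the upper edge of a region that is never occupied behaves like a random walk. Initially occupied sites wear the edge down. It is lifted by \emph{chimneys}: vertical segments, one site wide, that contain no initially occupied site and join the edge to a closed site above it. For $\D$, the edge loses $3p$ rows per column on average and gains $7q/(4p^2)$. The threshold is the value of $q$ at which the drift vanishes.

Several tools are borrowed. Chimneys are used as barriers in \cite{GHLS}, and we also take from there the device of finding a strip of length of order $L/p$ without occupied sites by trying many rows. Comparing the dynamics inside a barrier with a dynamics that has only small clusters follows \cite[Proposition~4]{GHS}, and merging rectangles goes back to \cite{AL}. Oriented percolation with a sprinkled nucleus is used in \cite{GH}.

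Section~\ref{sec:columns} describes the final configuration and computes the balance. Theorem~\ref{thm:block} is proved in Section~\ref{sec:block} and Theorem~\ref{thm:grow} in Section~\ref{sec:grow}.

\section{Reading the final state by columns}\label{sec:columns}

The site $(t,y)$ lies in column $t$ and row $y$. Intervals consist of integers, and distances are in the $\ell^\infty$ norm. For the rule $\D$ we set $j=\kappa=r=1$.

An initially occupied site is a \emph{seed}, and a set without seeds is \emph{free}. A \emph{gap} is a maximal free vertical interval; almost surely all gaps are finite. A site is \emph{vacant} if it is never occupied. An \emph{anchor} is a site that is closed, or that is not a seed and has at least $\kappa$ vacant sites among the $r$ nearest sites to its west.

\begin{lemma}\label{lem:hull}
The vacant sites of a gap are those between its lowest and highest anchors, inclusive, and there are none if it has no anchor. The only exception is that, under $\D$, a gap whose sole anchor is not closed has no vacant site.
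\end{lemma}

\begin{proof}
A site of the gap that is not an anchor is empty, and at least $j$ of the $r$ sites to its west are eventually occupied. It therefore becomes occupied if one of its vertical neighbors does. So occupation spreads from the seeds at the two ends of the gap until it meets anchors. Under $\D$, a sole anchor that is not closed then has two occupied neighbors and becomes occupied.

In the remaining cases, suppose that some site between the extreme anchors becomes occupied, and take a first one. It has an occupied vertical neighbor at that moment, so it is an extreme anchor. But a non-closed anchor can never be occupied under $\M(j,\kappa)$. Under $\D$ it needs both vertical neighbors, and one of them is not yet occupied.
\end{proof}

When $\kappa=1$, the \emph{shadow} of a closed site $x$ is the maximal free horizontal interval with left endpoint $x$; under $\D$ we keep only its first two sites. By Lemma~\ref{lem:hull}, all sites of a shadow are anchors. Given that $x$ is closed, let $\varphi(h)$ be the probability that some column met by its shadow is free in $h$ prescribed rows, other than the row of $x$. With $s=(1-p)^h$,
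$$
\varphi(h)=s+(1-s)(1-p)s\quad\text{for }\D,\qquad
\varphi(h)=\frac{s}{1-(1-s)(1-p)}\quad\text{for }\M(1,1).
$$
Write $\rho=q/p$. The mean loss $\beta$ and mean gain $\lambda$ of an edge will turn out to be
$$
\beta=\begin{cases}3p&\text{for }\D,\\ \binom{r-1}{j-1}p^j&\text{for }\M(j,\kappa),\end{cases}
\qquad
\lambda=\begin{cases}q\sum_{h\ge1}h\varphi(h)&\text{if }\kappa=1,\\[1ex]
\kappa\binom{r-1}{\kappa-1}\dfrac{\rho^\kappa}{(\kappa-1)^2p}&\text{if }\kappa\ge2.\end{cases}
$$

\begin{lemma}\label{lem:balance}
We have $\lambda=(1+O(p))\,(q/q_*)^\kappa\beta$.
\end{lemma}

\begin{proof}
For $\kappa\ge2$ this holds without error, since $\binom{r-1}{\kappa-1}=\binom{r-1}{j-1}$. Let $\kappa=1$ and $\theta=-\log(1-p)$. Then $\varphi(h)=(1+O(p))f(\theta h)$, where $f(x)=2e^{-x}-e^{-2x}$ for $\D$ and $f(x)=1/(1+e^{x-L})$ for $\M(1,1)$. As $f$ decreases, the total variation of $xf(x)$ is at most $2\int_0^\infty f$. Comparing the sum with an integral gives
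$$\lambda=(1+O(p))\,qp^{-2}\int_0^\infty xf(x)\,dx.$$
For $\D$ the integral is $7/4$. For $\M(1,1)$, substituting $x=L\pm v$ shows that it is
$$\frac{L^2}2+2\int_0^\infty\frac{v\,dv}{1+e^v}+O(p)=\frac{L^2}2+\frac{\pi^2}6+O(p).\qedhere$$
\end{proof}

Below, $p$ is small and $q_*/2\le q\le2q_*$. The positive constants $c,C$ depend only on the rule and may change from line to line, and $\gamma$ is chosen small compared with $c$. The notation $\tO$ hides powers of $L$. We will often use
\begin{equation}\label{eq:scales}
\rho\le p^c,\qquad \rho^\kappa=O(p\beta),\qquad G:=\lceil (j+4)L/p\rceil .
\end{equation}

Each of the next two sections defines a walk whose states $(t,b)$ consist of a column and a height. In both, the step rule is translation invariant, and whether a step from $(t,b)$ ends at $(u,b')$ is determined by the initial states in columns $t+1,\dots,u$. Successive steps are therefore independent and identically distributed. We write $X$ for the change of height in one step, and $S_i$ for the total change in $i$ steps.

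We also use the following result of \cite{LSS}: a $\{0,1\}$-valued field on $\Z^2$ with a fixed range of dependence, whose marginals tend to $1$, dominates a product measure whose density tends to $1$.

\section{Keeping the origin vacant}\label{sec:block}

Turning closed sites into empty ones can only enlarge the occupied set, so we may take $q=(1+\epsilon)q_*$ with $\epsilon=p^\gamma$. Let
$$
k=\lceil L\rceil,\quad m=(r+2)k,\quad w=2m,\quad n=\lceil L/(3p)\rceil,\quad n'=n+(k+1)r,\quad J=\lceil p^{-2/3}L^4\rceil .
$$
Column $u$ is \emph{clear at $z$} if $\{u\}\times[z-w,z+w]$ is free. Let $\sigma(t,z)$ be the first $u\ge t+2r$ such that all columns in $(u-r,u]$ are clear at $z$, or $t+(k+1)r$ if that is smaller.

Under $\M(j,\kappa)$, row $y$ is \emph{intact} over $(t,u]$ if no $r$ consecutive sites of $(t,u]\times\{y\}$ include $j$ seeds. Under $\D$, it is intact if $(t,u]\times\{y-1,y\}$ is free.

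Fix a state $(t,b)$. We say that a \emph{tip} forms at height $y\in(b,b+G]$ if:
\begin{itemize}
\item $(t,t+r]\times(b,b+G]$ contains exactly $\kappa$ closed sites, and they lie in different columns, one of which is $t+1$; and
\item one of them is in row $y$, while each other one, $(v,y')$, has $y'>y$ and $\{v\}\times[b-J,y']$ free.
\end{itemize}
For $\kappa=1$, the shadow of the tip is the shadow of its closed site. For $\kappa\ge2$, it is the maximal (possibly empty) free horizontal interval starting at $(t+r+1,y)$ and extending east. The step from $(t,b)$ is given by the first of the following cases that applies.
\begin{itemize}
\item[(S1)] Column $t+1$ is clear at $b$ and has no closed site in rows $(b,b+G]$. Go to $(t+1,b)$.
\item[(S2)] A tip forms at height $y$, and for some $u\le t+n$ all columns in $(u-r,u]$ meet its shadow and are free in rows $[b-J,y]$. Go to $(u,y)$, for the first such $u$.
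\item[(S3)] No tip forms, and one of the rows $b,b-1,b-2$ is intact over $(t,\sigma(t,b)]$. Go to $(\sigma(t,b),b')$, where $b'$ is the highest such row.
\item[(S4)] Otherwise, go to $(\sigma(t+n,b-J),\,b-J)$.
\end{itemize}
A step covers at most $n'\le G$ columns, and $|X|\le G$.

\begin{lemma}\label{lem:up}
If $\gamma$ is small enough, then $\E X\ge\epsilon\beta/2$.
\end{lemma}

\begin{proof}
We first bound the losses. Case (S1) fails with probability $\tO(p+\rho)$, and this depends only on column $t+1$. Under $\D$, the loss in (S3) is at most the number of seeds of the step in row $b$ plus twice the number in row $b-1$. Separating column $t+1$ from the later ones, we see that its mean is at most $3p+\tO((p+\rho)p)$.

Under $\M(j,\kappa)$, a loss in (S3) requires $j$ seeds among $r$ consecutive sites of row $b$. The probability that this happens with $(t+1,b)$ among the seeds is at most $\beta$. The probability that it happens further east while (S1) fails is $\tO((p+\rho)\beta)$. A loss of $2$ also requires such seeds in row $b-1$, and so has probability $\tO(\beta^2)$.

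Case (S4) requires a tip, which has probability $\tO(\rho^\kappa)$, or three rows that are not intact, which has probability $\tO(\beta^2)$. By \eqref{eq:scales} its contribution is $J\cdot\tO(p\beta)=\tO(p^{1/3}\beta)$. The total mean loss is thus at most $(1+O(p^c))\beta$.

We turn to the gain in (S2). Given all seeds and the positions of $\kappa$ closed sites, the rectangle in the definition of a tip has no further closed site with probability $1-O(Gq)$.

Let $\kappa=1$. A shadow has more than $n$ sites with probability at most $p^{1/3}$, so the mean gain is at least
$$
(1-O(Gq))\,q\sum_{h=1}^G h\bigl(\varphi(h+J)-p^{1/3}\bigr)\ge\lambda-\tO(qJG+qG^2p^{1/3})=\lambda-\tO(p^{1/3}\beta).
$$
Here we used $\varphi(h)\le2(1-p)^h/p$ to discard the terms of $\lambda$ with $h>G$.

Let $\kappa\ge2$ and $1\le h\le L/(2rp)$. There are $\kappa\binom{r-1}{\kappa-1}$ ways to choose the columns of a tip and the one that holds the lowest closed site. Moreover,
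$$\sum_{h'=h+1}^Gq(1-p)^{h'+J}=(1-O(p^c))\rho(1-p)^h.$$
So a tip forms at height $y=b+h$ with probability at least
$$(1-O(p^c))\,\kappa\tbinom{r-1}{\kappa-1}\,q\,\bigl(\rho(1-p)^h\bigr)^{\kappa-1}.$$
Given this, consider $\lfloor p^{-2/3}\rfloor$ successive groups of $r$ columns following column $t+r$. Row $y$ is free over all of them with probability $1-O(p^{1/3})$. The groups are independently free in rows $[b-J,y]$, each with probability at least $p^{1/2}/2$. Hence (S2) applies with conditional probability $1-O(p^{1/3})$. Since
$$\sum_{h\le L/(2rp)}h(1-p)^{(\kappa-1)h}=\frac{1-O(p^c)}{(\kappa-1)^2p^2},$$
the mean gain is at least $(1-O(p^c))\lambda$.

In all cases $\E X\ge\lambda-\beta-O(p^c\beta)$, and Lemma~\ref{lem:balance} completes the proof.
\end{proof}

Let $T$ be an integer with $G\le T\le p^{-C}$, to be chosen later, and let $R=[-10TG,10TG]^2$. Consider the following conditions.
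\begin{itemize}
\item[(R1)] Every square of side $3w$ contains fewer than $k$ of the seeds in $R$.
\item[(R2)] Whenever $|t|,|b|\le5TG$, there is $y_0\in[b-J+m,b-3]$ such that $(t,t+n']\times\{y_0-1,y_0\}$ is free and no seed is within distance $w$ of $(t,y_0)$. The same holds after reflection in the horizontal axis.
\end{itemize}
Condition (R1) fails with probability at most $C|R|(9w^2p)^k$. In (R2), each $(t,b)$ has at least $J/(3w)$ candidates for $y_0$ that depend on disjoint sets of sites, and each succeeds with probability at least $p^{2/3}/2$. So (R2) fails with probability at most $C|R|e^{-cL^3}$. Both bounds are smaller than any power of $p$.

Start with the seeds in $R$, viewed as rectangles. As long as two rectangles are within distance $r+2$, replace them by the smallest rectangle containing both. Let $H$ be the union of the final rectangles. Under (R1), it has three properties.
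\begin{itemize}
\item[(H1)] Each final rectangle has diameter less than $m$.
\item[(H2)] If exactly the sites of $H$ are occupied, the rule occupies no further site.
\item[(H3)] Among any $m+1$ consecutive rows, one avoids $H$ in any given $r+1$ consecutive columns.
\end{itemize}
Indeed, a rectangle built from $i$ seeds has diameter at most $(r+2)(i-1)$. The first one built from at least $k$ seeds would have diameter less than $2m$, against (R1). This gives (H1). Any sites of $H$ that together occupy a site $x$ are within distance $r+2$ of each other. They lie in one rectangle, which then contains $x$, giving (H2). Final rectangles that meet the same $r+1$ consecutive columns are at vertical distance more than $r+2$, which with (H1) gives (H3).

Condition (R1) also ensures that the last $r$ columns of a step of type (S3) or (S4) are clear at $b$ or $b-J$, respectively, since one of $k$ successive groups of $r$ columns must be clear.

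There is a \emph{nucleus} at $t_0$ if, in every column of $(t_0-r,t_0]$, the sites in rows $\pm G$ are closed and the interval between them is free. From $t_0$ we run two walks: the one defined above, from $(t_0,G)$, and its mirror image in the horizontal axis, from $(t_0,-G)$.

\begin{lemma}\label{lem:barrier}
Assume (R1) and (R2). Suppose that there is a nucleus at some $t_0\in[-T,-G]$, and that for their first $2T$ steps the two walks stay at heights at least $G$ and at most $-G$, respectively. Then every eventually occupied site of $[-G/2,G/2]^2$ lies in $H$.
\end{lemma}

\begin{proof}
We assign a \emph{top} $b_v$ to each column $v$. In the nucleus, $b_v=G$. For a step of the upper walk from $(t,b)$, take $y_0$ from (R2). In cases (S1) and (S3), all columns of the step have its final height as their top. In case (S4) the top is $y_0$. In case (S2) it is $y$ in the last $r$ columns and $y_0$ before them. Define \emph{bottoms} $a_v$ from the lower walk in the same way, and let $Z=\{(v,z):a_v\le z\le b_v\}$. All tops are at least $G-J$, so $Z$ contains $[-G/2,G/2]^2$.

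We prove the following by induction on $v$.
\begin{itemize}
\item[(i)] All sites of $Z\setminus H$ in column $v$ are vacant.
\item[(ii)] If $(v,z)$ is a state of the upper walk, then $(v-r,v]\times[z-3,z]$ is vacant and the tops of these columns are at least $z$. The mirror statement holds for the lower walk.
\end{itemize}
Both hold in the nucleus, by Lemma~\ref{lem:hull}. Let $v$ belong to a step from $(t,b)$, and assume both for earlier columns.

We make two observations. First, rows $y_0-1$ and $y_0$ lie in $Z\setminus H$ over $(t-r,t]$, by (ii), (R2) and (H1). So they are vacant there. As they are free afterwards, they consist of vacant anchors throughout the step. Second, by (H3) and (i), column $v$ has an anchor in any $m+1$ consecutive positive rows that do not rise above any of the $r$ preceding tops.

Call $(v,z)\in Z$ \emph{exposed} if $z=b_v$ or $z$ exceeds one of the $r$ preceding tops. We check (ii), and also that every exposed site is vacant or a seed. By (ii) for the state $(t,b)$, only the top site is exposed, except in the last $r$ columns of case (S2).

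\emph{Case (S1).} The sites in rows $[b-3,b]$ are anchors, and so are vacant.

\emph{Case (S2).} The shadow consists of anchors. For $\kappa=1$ we have already seen this. For $\kappa\ge2$, each of the $\kappa-1$ higher closed sites shares its gap with the anchor in row $y_0$. Thus row $y$ is vacant in all $\kappa$ columns of the tip. Each successive site of the shadow then has at least $\kappa$ vacant sites among the $r$ to its west, and is itself vacant. In the last $r$ columns, the anchors in rows $y_0$ and $y$ share a gap. So all of the rows $[y_0,y]$ are vacant there, and they include $[y-3,y]$ and all exposed sites. In earlier columns the top site is in row $y_0$, and is vacant.

\emph{Case (S3).} Under $\D$, rows $b'-1$ and $b'$ are free and remain vacant anchors. Under $\M(j,\kappa)$, induction along the intact row $b'$ shows that each of its sites has at most $j-1$ non-vacant sites among the $r$ to its west. It is therefore a seed or a vacant anchor. Each of the last $r$ columns is clear at $b$, and has anchors in row $b'$ and in $[b'-3-m,b'-3]$. So rows $[b'-3,b']$ are vacant there.

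\emph{Case (S4).} The top site is in row $y_0$, and is vacant. Each of the last $r$ columns is clear at $z=b-J$, and has anchors in $[z,z+m]$ and in $[z-3-m,z-3]$. So rows $[z-3,z]$ are vacant there.

The same statements hold at the bottom. If (i) fails, let $x$ be a first site of $Z\setminus H$ in column $v$ to become occupied. It is not a seed, so it is not exposed at the top or bottom. Its vertical neighbors and the $r$ sites to its west therefore lie in $Z$. Those that are occupied before $x$ lie in $H$, by the choice of $x$ and the induction hypothesis. This contradicts (H2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:block}]
Let $\mu=\E X\ge p^{j+1}$ and $M_i=\max(S_0,\dots,S_i)$. Reversing the order of the steps gives
$$\E(M_i-M_{i-1})\le G\,\P(S_1>0,\dots,S_i>0).$$
The probabilities on the right decrease in $i$, and $\E M_i\ge\mu i$. So each of them is at least $\mu/G$.

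Put $N=\lceil p^{-2j-5}\rceil$. Call $t$ a \emph{launch} if there is a nucleus at $t$ and the two walks from $t$ stay at heights at least $G$ and at most $-G$ for $N$ steps. These three requirements depend on disjoint sets of sites, because the upper walk reads only positive rows until it drops below $G$. Thus $t$ is a launch with probability at least
$$q^{2r}(1-p)^{2Gr}(\mu/G)^2\ge p^{C_1}$$
for a constant $C_1$. This event depends on $r+Nn'$ consecutive columns. Take $T=G+\lceil p^{-C_1-1}\rceil(r+Nn')$. Then $[-T,-G]$ contains a launch with probability at least $1-e^{-1/p}$.

By Hoeffding's inequality, $\P(S_i<0)\le\exp(-i\mu^2/(2G^2))$, which is at most $\exp(-p^{-1/2})$ for $i\ge N$. We take a union bound over $N\le i\le2T$, over $t\in[-T,-G]$, and over the two walks. It follows that the hypotheses of Lemma~\ref{lem:barrier} hold on an event $\mathcal E$ that depends only on $R$, and whose complement has probability smaller than any power of $p$.

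On $\mathcal E$, if the origin is eventually occupied, then its cluster lies in one rectangle of $H$. If the origin is in $H$ but is not a seed, then two seeds are within distance $m$ of it. This has probability $O(m^4p^2)$, which proves the first claim.

Call $x$ \emph{bad} if the translate of $\mathcal E$ by $x$ fails. Every site of an infinite occupied cluster is bad. Tile $\Z^2$ by squares of side $10TG$, and mark those that contain a bad site. The marks have a bounded range of dependence, and their probability tends to $0$. By \cite{LSS}, for small $p$ there is almost surely no infinite path of marked squares.
\end{proof}

\section{Filling the lattice}\label{sec:grow}

We now take $q=(1-\epsilon)q_*$ with $\epsilon=p^\gamma/2$, and define a new walk that bounds the edge of a vacant region from above. At a state $(t,b)$, the \emph{window} is the set of rows $I=[b-3G,b+3G]$.

\medskip\noindent\emph{The step for $\kappa=1$.} Suppose that column $t+1$ has no closed site in $I$. Then take a \emph{short} step to $(t+1,b-d)$. Here $d=2$ if the rule is $\D$ and $(t+1,b-1)$ is a seed. Otherwise $d=1$ if $(t+1,b)$ is a seed, and $d=0$ if not.

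If column $t+1$ has a closed site in $I$, call the lowest one, $(t+1,y)$, the \emph{trigger}, and take a \emph{long} step. It goes to $(t+G,y)$ if $y>b$ and some column in $(t,t+G]$ that meets the shadow of the trigger is free in rows $[b,y]$. Otherwise it goes to $(t+G,b)$.

\medskip\noindent\emph{The step for $\kappa\ge2$.} If column $t+1$ has no closed site in $I$ and $(t+1,b)$ is not a seed, take a \emph{quiet} step to $(t+1,b)$. Otherwise, let $\tau$ be the first $u\ge t+2r$ such that $(u-r,u]\times I$ has no closed site, or $t+(\kappa+2)r$ if that is smaller. There are three outcomes.
\begin{itemize}
\item \emph{Erode} to $(\tau,b-1)$ if $(t,\tau]\times I$ has no closed site and $(t,t+r]\times\{b\}$ has at least $j$ seeds.
\item \emph{Jump} to $(\tau,b+h)$, where $1\le h\le G$, if $(t,\tau]\times I$ has exactly $\kappa$ closed sites, arranged as follows. They lie in different columns among some $r$ consecutive ones. One is in row $b+h$, and each other one, $(v,y')$, has $y'>b+h$ and $\{v\}\times[b,y']$ free.
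\item Go to $(\tau,b)$ in all other cases.
\end{itemize}

\begin{lemma}\label{lem:down}
If $\gamma$ is small enough, then $\mu:=-\E X\ge\epsilon\beta/2$. Also, $\E X^2=\tO(\beta/p)$, and the mean number of columns in a step is $1+o(1)$.
\end{lemma}

\begin{proof}
Let $\kappa=1$. The walk rises by $h$ with probability at most $q\varphi(h)$, so the mean gain is at most $\lambda$. The mean loss is at least $\beta-O(p^2+pGq)$.

Let $\kappa\ge2$. Counting as in Lemma~\ref{lem:up}, the jumps that use a closed site in column $t+1$ contribute at most
$$\kappa\tbinom{r-1}{\kappa-1}\,q\sum_{h\ge1}h\bigl(\rho(1-p)^h\bigr)^{\kappa-1}=(1+O(p))\lambda .$$
Any other jump requires a seed at $(t+1,b)$, so these contribute $O(Gp(Gq)^\kappa)=\tO(p\beta)$. Erosion has probability at least $(1-O(p+Gq))\beta$.

In both cases $\E X\le\lambda-\beta+O(p^c\beta)$, and we apply Lemma~\ref{lem:balance}. The walk falls, by at most $2$, with probability $O(\beta)$. It rises, by at most $3G$, with probability $O((Gq)^\kappa)=\tO(p\beta)$. This bounds $\E X^2$. The mean number of columns is $1+O(G^2q)$ if $\kappa=1$, and $1+O(p+Gq)$ if $\kappa\ge2$.
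\end{proof}

Let $K=2\lceil\epsilon^{-2}p^{-1}\rceil$, and redefine $T=2\lceil3K/\mu\rceil$. Put $\Lambda=10G$ if $\kappa=1$, and $\Lambda=(\kappa+3)r$ if $\kappa\ge2$.

Run the walk from $(0,-K)$. Set $b_0=-K$, and for $u\ge1$ let $b_u$ be the final height of the step that contains column $u$. We make one exception: if $\kappa\ge2$ and the step from $(t,b)$ erodes, then $b_u=b$ for $t<u\le t+r$. Define $a_u$ in the same way from the mirror-image walk started at $(0,K)$.

The box $B=[-\Lambda,T+\Lambda]\times[-9K,9K]$ is \emph{good} if it satisfies the following conditions.
\begin{itemize}
\item[(G1)] No $G$ consecutive sites of a row or column of $B$ are free.
\item[(G2)] Every rectangle in $B$ with $\Lambda$ columns and $10\kappa G$ rows has at most $\kappa$ closed sites. If it has exactly $\kappa$, they are in different rows.
\item[(G3)] No closed site in columns $[-\Lambda,0]$ is within distance $3G$ of the rows $\pm K$.
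\item[(G4)] The numbers $a_u$ and $-b_u$ lie in $[2K/3,8K]$ for $0\le u\le T$, and are at least $3K$ for $T-r<u\le T$.
\end{itemize}
This event depends only on the initial states in $B$.

\begin{lemma}\label{lem:good}
If $\gamma$ is small enough, then $\P(B\text{ is good})\to1$ as $p\to0$.
\end{lemma}

\begin{proof}
We have $|B|=O(\epsilon^{-5}p^{-2}\beta^{-1})$. Condition (G1) fails with probability at most $2|B|p^{j+4}=O(\epsilon^{-5}p^2)$.

The probability that a rectangle in (G2) has $\kappa+1$ closed sites is $O(|B|q(\Lambda Gq)^\kappa)$. By \eqref{eq:qstar} and \eqref{eq:scales}, this is $\tO(\epsilon^{-5}p)$ if $\kappa=1$, and $\tO(\epsilon^{-5}\rho)$ if $\kappa\ge2$. For $\kappa\ge2$, the probability that one has $\kappa$ closed sites with two in a row is $O(|B|q^2(Gq)^{\kappa-2})=\tO(\epsilon^{-5}p)$. Condition (G3) fails with probability $O(\Lambda Gq)$. All these bounds tend to $0$.

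By Kolmogorov's inequality and Lemma~\ref{lem:down},
$$\P\Bigl(\max_{i\le T}|S_i+\mu i|>K/4\Bigr)\le\frac{16\,T\,\E X^2}{K^2}=\tO\Bigl(\frac1{\epsilon pK}\Bigr)=\tO(\epsilon).$$
By Markov's inequality, with probability tending to $1$ the first $T/2$ steps cover at most $T-r$ columns. Since $6K\le\mu T\le6K+2\mu$, these two estimates give (G4).
\end{proof}

A closed site far from the edges leaves only a small trace, which we call \emph{debris}. Under $\D$, the debris is the set of closed sites. Under $\M(1,1)$, it is the union of the shadows. For $\kappa\ge2$, the site $(u,y)$ is debris if column $u$ has a closed site in $[y-G,y]$ and one in $[y,y+G]$. Closed sites are debris in every case. We call $B$ \emph{invaded} if all vacant sites of $(-r,0]\times(-K,K)$ are debris.

\begin{lemma}\label{lem:spread}
If $B$ is good and invaded, then all vacant sites in
$$[0,T]\times[-K/2,K/2]\qquad\text{and}\qquad(T-r,T]\times[-2K,2K]$$
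are debris. This remains true if some additional empty sites, not counted as seeds, are occupied at the start.
\end{lemma}

\begin{proof}
We use only the first paragraph of the proof of Lemma~\ref{lem:hull}, which shows that certain sites become occupied. It is unaffected by additional occupied sites. By (G1), all gaps and shadows that we meet have fewer than $G$ sites.

\medskip\noindent\emph{The case $\kappa=1$.} We first claim that if the shadow of a closed site $x'=(t',y')$ contains $(u,y')$, where $1\le u\le T$ and $|y'-b_{u-1}|\le G$, then $x'$ is the trigger of the step containing $u$.

Note that $0\le u-t'<G$. Suppose that all columns from $\max(t',1)$ to $u$ belong to short steps. These steps move the walk by at most $2G$ in total, so $y'$ is in the window of the first of them. If $t'\ge1$, that step is then not short, and if $t'\le0$, condition (G3) fails. So some long step meets these columns. Let $(t'',y'')$ be the trigger of the last one. Then $|t''-t'|<G$ and $|y''-y'|\le3G+2G+G$. By (G2) this trigger is $x'$, and its step contains $u$. The claim follows.

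We now show by induction on $u$ that every vacant site $(u,z)$ with $b_u<z<a_u$ is debris. By (G4), this suffices. By the induction hypothesis, the anchors of column $u$ strictly between $b_{u-1}$ and $a_{u-1}$ lie in shadows. Let $\Gamma$ be the gap of $(u,z)$. If $\Gamma$ lies strictly between $b_{u-1}$ and $a_{u-1}$, then by (G2) it has at most one anchor. This anchor must be $(u,z)$, and under $\D$ it must be closed. So it is debris.

Otherwise we may assume, by symmetry, that $\Gamma$ reaches down to $b:=b_{u-1}$ or below. As $z>b_u\ge b-2$, all of $\Gamma$ is within distance $G$ of $(u,b)$. We derive a contradiction from the claim.

In a short step, $\Gamma$ has no closed site and no anchor above $b$, so $b-d<z\le b$. If $d=1$, then $(u,z)$ is a seed. If $d=2$, then $(u,b-1)$ is a seed, so $(u,z)=(u,b)$ is the sole anchor of $\Gamma$ and becomes occupied. In a long step, $z>b_u\ge b$. The highest anchor of $\Gamma$ then lies in the shadow of the trigger, in a row $y>b_u$. So the step does not rise to $y$, and $b$ is its starting height. But $\Gamma$ contains the rows $[b,y]$, so the step does rise to $y$.

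\medskip\noindent\emph{The case $\kappa\ge2$.} A debris site that is not closed accounts for two closed sites in its column. Hence (G2) implies that
\begin{equation}\label{eq:noray}
\text{no $r$ consecutive sites of a row include $\kappa$ debris sites}
\end{equation}
in the region that we consider. Condition (G2) also implies that every step that is not quiet ends with $r$ columns that have no closed site in its window.

We show by induction on $u\ge1$ that
\begin{equation}\label{eq:anchors}
\text{every anchor $(u,y)$ with $b_u<y<a_u$ is closed.}
\end{equation}
By symmetry we consider only $y\le0$. If \eqref{eq:anchors} holds in column $v$ and $(v,y)$ is vacant, with $b_v<y\le0$, then the highest anchor of its gap is a closed site $(v,y')$ with $y\le y'<y+G$. The lowest anchor is closed or lies at height at most $b_v$. So $(v,y)$ is either debris or \emph{attached}, by which we mean that $\{v\}\times[b_v,y']$ is free; in the latter case $y'<b_v+G$. Thus \eqref{eq:anchors} and (G4) imply the lemma.

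If \eqref{eq:anchors} holds up to column $t$ and $(t,b)$ is a state of the walk, then
\begin{equation}\label{eq:reset}
\text{all vacant sites of $(t-r,t]\times(b,0]$ are debris, and lie above row $b+G$.}
\end{equation}
For $t=0$ this follows from (G3), since $B$ is invaded. It is preserved by a quiet step, whose column has no closed site in $(b,b+2G]$. It holds after any other step, because the last $r$ columns have no closed site in the $2G$ rows above the final height.

Now let $u$ belong to the step from $(t,b)$, and suppose that $(u,y)$ is a non-closed anchor with $\max(b,b_u)<y\le0$. There are $\kappa$ columns $v\in[u-r,u)$ in which $(v,y)$ is vacant. Each of these sites is debris or attached, so each of the columns has a closed site in $[y,y+G]$. By \eqref{eq:noray} and \eqref{eq:reset}, at least one of the sites is attached and has $v>t$. In particular, the step is not quiet, and $y<b_v+G\le b+2G$. By (G2), these $\kappa$ closed sites are the only ones in $(t-r,\tau]\times I$, and they lie in different rows.

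If the step jumps to $b+h$, there is another closed site in row $b+h<y$, which is impossible. If it does not jump, then $y<b+G$, and by \eqref{eq:reset} all $\kappa$ columns belong to the step. So the step does not erode, and $b_v=b$ throughout. Except possibly in the column of the lowest closed site, $(v,y)$ is not closed. It is then not debris either, so it is attached. The lowest closed site is thus in a row $b+h$ with $1\le h<G$, and all the others are joined to row $b$ by free intervals. So the step jumps, a contradiction.

It remains to consider $y=b$ when the step erodes and $u>t+r$. This step has no closed site in its window. By what we have just proved, a site of row $b$ in this step can therefore be vacant only if it is an anchor. The interval $(t,t+r]\times\{b\}$ has at most $r-j=\kappa-1$ vacant sites. So $(t+r+1,b)$ is not an anchor and is not vacant, and the same follows for each later site of row $b$ in the step. This proves \eqref{eq:anchors}.
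\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grow}]
Apply the construction of this section with $p'=p-p^2$ in place of $p$. Since $q_*(p')=(1+O(p))q_*(p)$, monotonicity lets us assume that $q=(1-\epsilon)q_*(p')$, with $\epsilon=(p')^\gamma/2$. To recover the density $p$, we \emph{sprinkle}: each empty site is additionally occupied, independently, with probability $p^2/(1-p'-q)$. Sprinkled sites are not counted as seeds.

For $i+l$ even, let $B_{i,l}=B+(iT,lK/2)$. Its \emph{corridor} is the corresponding translate of $[0,T]\times[-K/2,K/2]$. The events that these boxes are good have a bounded range of dependence. The survival probability of oriented site percolation tends to $1$ with its density \cite{Dur}. So by Lemma~\ref{lem:good} and \cite{LSS}, with probability tending to $1$ there is an infinite sequence of good boxes $B_{i,l_i}$, $i\le0$, with $l_0=0$ and $|l_i-l_{i-1}|=1$. Choose one as a function of the configuration before sprinkling.

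A box is invaded if all empty sites in its translate of $(-r,0]\times(-K,K)$ are sprinkled. Along the sequence these events are conditionally independent, with probabilities bounded away from $0$. So almost surely infinitely many of them occur. By Lemma~\ref{lem:spread}, if $B_{i,l}$ is good and invaded, then $B_{i+1,l\pm1}$ are invaded. Hence all boxes in the sequence are invaded, and all vacant sites in their corridors are debris. The origin lies in the last corridor, and it is debris with probability $O(Gq)\to0$. This proves the first claim.

For the second, consider a path of debris in the union of the corridors, with diagonal steps allowed. By (G2), its diameter is $O(G)$. For $\kappa=1$, this is because shadows are short and far apart. For $\kappa\ge2$, each debris site has a closed site within distance $G$ in its column, so a path that meets $\kappa+1$ columns or $\kappa(2G+1)+1$ rows would violate (G2).

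Since $G=o(K)$ and $T\ge K$, planar duality gives an eventually occupied vertical crossing of each corridor. It also gives an eventually occupied horizontal crossing of each pair of successive corridors, within the rows that they share. These crossings join to form an infinite cluster. Such a cluster thus exists with positive probability, and by ergodicity it exists almost surely.
\end{proof}

\end{document}
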